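\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newenvironment{Proof}{\noindent{\sl Proof} }{ $\diamondsuit$\par\medskip}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Cer}{{\rm Cer}}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\diag}{{\rm diag}}
\begin{document}
\title{On Ceresa Cycles of Fermat Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We relate the $p$-adic Abel-Jacobi image of the Ceresa cycle of the curve $Y^N=X^a(1-X)^b$ to cyclotomic units. For $N$ prime to $6$, we deduce that this cycle has finite order modulo algebraic equivalence if and only if the curve is hyperelliptic.
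\end{abstract}

Let $C$ be the smooth projective curve with equation $Y^N=X^a(1-X)^b$, where $a$, $b$ and $c=-a-b$ are nonzero modulo $N$ and generate $\Z/N\Z$. It is a cyclic quotient of the Fermat curve of degree $N$. Let $\Cer(C)=C-C^-$ be its Ceresa cycle in $\Jac(C)$. Modulo algebraic equivalence, the Ceresa cycle vanishes for a hyperelliptic curve and has infinite order for a very general curve of genus at least $3$ (\cite{CER}).

Since the work of Harris (\cite{HAR}), Fermat curves and their quotients have been the main explicit test cases. Infinite order modulo algebraic equivalence was proved by Bloch for the Fermat quartic (\cite{BLO}) and by Kimura for the Klein quartic, which has $N=7$ (\cite{KIM}). Otsubo and Tadokoro obtained numerical nonvanishing results in degrees up to $1000$ (\cite{OTS}, \cite{TAD}), but these do not give infinite order. Eskandari and Murty showed that the complex Abel-Jacobi image has infinite order for the Fermat curve of prime degree $p>7$, and they conjectured the same for its non-hyperelliptic quotients (\cite{EM}). Nemoto proved this when $a^2+ab+b^2\equiv0\pmod p$ (\cite{NEM}). These two results concern rational equivalence. The recent method of Shnidman and Sweeting (\cite{SS}) needs a place where the reduction of the jacobian has a toric part, and there is none here. In the other direction, there are non-hyperelliptic quotients whose Ceresa cycle has finite order modulo algebraic equivalence for $N=9$ (\cite{BS}) and $N=12$ (\cite{LS}).

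We settle the problem for all $N$ prime to $6$ (Theorem \ref{main}):
\begin{center}
{\sl $\Cer(C)$ has finite order modulo algebraic equivalence\\ if and only if $C$ is hyperelliptic.}
\end{center}
The two examples above show that some hypothesis on $N$ is needed. When $N=p$ is prime and $C$ is not hyperelliptic, we also show that the images of $\Cer(C)$ under the endomorphisms of $\Jac(C)$ generate a group of rank at least $(p-1)(p-11)/24$ in the Griffiths group (Theorem \ref{prime}). Our method is $p$-adic. It gives the $p$-adic form of the conjecture of Eskandari and Murty, and its consequence for Chow groups, but not the statement on the complex Abel-Jacobi map.

The idea is to evaluate the Abel-Jacobi class on a commutator of the Galois group. The result is governed by one analytic function $R$ of a triple of characters. We compute $R$ on two degenerate loci, using the link between Jacobi sums and cyclotomic units due to Iwasawa, Ihara and Anderson (\cite{IWA}, \cite{IHA1}, \cite{AND}). Congruences, and the vanishing of $R$ for hyperelliptic curves, then give the cases we need. Commutators of this kind were first studied by Ihara (\cite{IHA2}). The proof uses the vanishing of $K_4(\Z)$, $K_8(\Z)$ and $K_2(\Z[\zeta_5])$, but no unproved case of Vandiver's Conjecture.

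\section{Notations}

From now on $N$ is prime to $6$. Permuting $a,b,c$, or multiplying them by a unit, does not change $C$ over $\overline\Q$. If two of them are equal, then $C$ is isomorphic to the hyperelliptic curve $Y^N=X(1-X)$. This is always so for $N=5$. Until Theorem \ref{main} we assume $N>5$, so that $C$ has genus at least $3$.

Let $p\geq5$ be a prime. We view $\overline\Q$ inside both $\mathbb C$ and $\overline\Q_p$. Let $\cal O$ be the valuation ring of $\overline\Q_p$ and $v$ the valuation with $v(p)=1$. We write ${\bf e}(r)=\exp(2\pi ir)$ and $\zeta_n={\bf e}(1/n)$, and $\omega$ is the Teichm\"uller character.

Let $G=\Gal(\overline\Q/\Q^{ab})$. For $\sigma\in G$, define $\kappa_\sigma:(\Q^{ab})^*\to\Z_p$ by
$$\sigma(\eta^{1/p^n})=\zeta_{p^n}^{\kappa_\sigma(\eta)}\eta^{1/p^n}.$$
It vanishes on roots of unity. Given $\sigma,\tau\in G$ and two functions $\varphi,\varphi'$ on $G$, we set:
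$$\varphi\wedge\varphi'=\varphi_\sigma\varphi'_\tau-\varphi_\tau\varphi'_\sigma .$$

Let $\Pi$ be the profinite fundamental group of $\mathbb P^1_{\overline\Q}\setminus\{0,1,\infty\}$ at the tangential base point $\overrightarrow{01}$. It is free on the usual loops $x,y$ around $0,1$, and we put $z=(xy)^{-1}$. A continuous character $\chi:\Pi\to{\cal O}^*$ is written
$$\chi=(\alpha,\beta,\gamma)=(\chi(x),\chi(y),\chi(z)),\qquad\alpha\beta\gamma=1.$$
It is {\sl nondegenerate} if $\alpha,\beta,\gamma\neq1$. A nondegenerate character of finite order is $({\bf e}(r),{\bf e}(s),{\bf e}(t))$ with $0<r,s,t<1$. We set $\varepsilon(\chi)=1$ if $r+s+t=1$, that is if $r+s<1$, and $\varepsilon(\chi)=-1$ if $r+s+t=2$. Thus $\varepsilon(\chi^{-1})=-\varepsilon(\chi)$. The curve $C$ corresponds to the kernel of
$$\chi_C=(\zeta_N^a,\zeta_N^b,\zeta_N^c).$$

A {\sl triple} consists of three characters $\chi_i=(\alpha_i,\beta_i,\gamma_i)$ with $\chi_1\chi_2\chi_3=1$. It is {\sl admissible} if the $\chi_i$ are nondegenerate powers of $\chi_C$. Its {\sl conjugates} are then the triples $(\chi_1^t,\chi_2^t,\chi_3^t)$ with $t$ prime to $N$. An admissible triple has {\sl level three} if $\varepsilon$ is constant on one of its conjugates.

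Each residue class of $({\cal O}^*)^n$ has a {\sl centre}, namely its unique point of finite order prime to $p$. We call a function on $({\cal O}^*)^n$ {\sl analytic} if, on each residue class, it is a power series around the centre with coefficients in the ring of integers of a finite unramified extension of $\Q_p$. The elements of $\Z_p[[\widehat\Z^n]]$ are analytic functions.

\section{Background on Ceresa Cycles and Jacobi Sums}

For a character $\chi$, let $D_\chi:\Pi\to\cal O$ be the continuous map such that
$$D_\chi(ww')=D_\chi(w)+\chi(w)D_\chi(w'),\qquad D_\chi(x)=0,\quad D_\chi(y)=1.$$
Let $\chi$ run through the nondegenerate powers of $\chi_C$. The restrictions of the $D_\chi$ to ${\rm Ker}\,\chi_C$ form a basis of $H^1(C,\overline\Q)$, and the covering group acts on them by distinct characters. The class $D_\chi$ has type $(1,0)$ for one value of $\varepsilon(\chi)$ and type $(0,1)$ for the other (see \cite{KR}). The cup product of $D_\chi$ and $D_{\chi'}$ is nonzero exactly when $\chi\chi'=1$.

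The base point of $\Pi$ determines a point $o$ of $C$ above $0$, rational over $\Q(\zeta_N)$. We use it to embed $C$ in $\Jac(C)$. Let $\pi$ be the pro-$p$ fundamental group of $(C_{\overline\Q},o)$, let $H=H_1(C_{\overline\Q},\Q_p)$, and let $\theta\in\Lambda^2H$ be the class of $C$.

A homologically trivial $1$-cycle $Z$ on $\Jac(C)$, defined over a number field $k\supset\Q(\zeta_N)$, has an Abel-Jacobi class $\cl(Z)\in H^1(k,\Lambda^3H(-1))$. If $g\in\Gal(\overline\Q/k)$ acts trivially on $H$, the value $\cl(Z)(g)$ is well defined and additive in $g$. For an admissible triple $\underline\chi$ we set:
$$\langle Z,g\rangle_{\underline\chi}=(D_{\chi_1}\wedge D_{\chi_2}\wedge D_{\chi_3})(\cl(Z)(g))\in\overline\Q_p .$$
We need two results of Hain and Matsumoto (\cite{HM}, Theorem 3 and \S4):
\begin{itemize}
\item[(HM1)] If $g$ acts trivially on $H$, the map $w\mapsto g(w)w^{-1}$ on $\pi$ induces a linear map from $H$ to $([\pi,\pi]/[\pi,[\pi,\pi]])\otimes\Q_p=\Lambda^2H/\theta$. Up to a nonzero constant, it is the contraction with $\cl(\Cer(C))(g)$ for the intersection form.
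\item[(HM2)] With coefficients taken modulo $H\wedge\theta$, the class $\cl(\Cer(C))$ does not depend on the base point.
\end{itemize}
The first part of the next Lemma goes back to Bloch (\cite{BLO}).

\begin{Lemma}\label{vanish}
Let $\underline\chi$ be an admissible triple and let $g$ act trivially on $H$.

\noindent 1) If $\underline\chi$ has level three and $Z$ has finite order modulo algebraic equivalence, then $\langle Z,g\rangle_{\underline\chi}=0$.

\noindent 2) If $C$ is hyperelliptic, then $\langle\Cer(C),g\rangle_{\underline\chi}=0$.
\end{Lemma}
\begin{Proof}
We may replace $g$ by a power, so we may enlarge $k$.

1) A multiple of $Z$ is the image of a divisor of degree zero on a smooth projective curve $T$ under a correspondence $\Gamma$. It is enough to show that $D_{\chi_1}\otimes D_{\chi_2}\otimes D_{\chi_3}$ vanishes on the image of
$$\Gamma_*:H_1(T,\Q)\longrightarrow\Lambda^3H_1(C,\Q)\subset H_1(C,\Q)^{\otimes3}.$$
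This image is a Hodge structure of level at most one. The linear form factors through the projection onto one rational isotypic component $M$ of $H_1(C,\Q)^{\otimes3}$ under $\mu_N^3$. All multiplicities are at most one, so $M$ is a simple $\Q[\mu_N^3]$-module. Hence the largest Hodge substructure of $M$ of level at most one is $0$ or $M$. It is $0$, because the eigenlines of $M$ correspond to the conjugates of $\underline\chi$, and one of them is a product of three lines of the same Hodge type.

2) The cycle is zero if the base point is a Weierstrass point. Since $\chi_i\chi_j\neq1$, the form $D_{\chi_1}\wedge D_{\chi_2}\wedge D_{\chi_3}$ vanishes on $H\wedge\theta$, and (HM2) applies.
\end{Proof}

Let $\sigma\in G$. By \cite{IHA3}, $\sigma(z)$ is conjugate to $z$, and
$$\sigma(x)=x,\qquad\sigma(y)=f_\sigma^{-1}yf_\sigma,$$
where $f_\sigma\in[\Pi,\Pi]$ measures the action of $\sigma$ on the straight path from $0$ to $1$. Therefore $D_\chi\circ\sigma=F_\sigma(\chi)D_\chi$, with
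$$F_\sigma(\chi)=F_\sigma(\alpha,\beta)=1+(\beta-1)D_\chi(f_\sigma).$$
The map $\sigma\mapsto F_\sigma$ is a homomorphism to $\Z_p[[\widehat\Z^2]]^*$. Let $\psi_\sigma(\alpha)$ be the value of $D_\chi(f_\sigma)$ at $\chi=(\alpha,1,\alpha^{-1})$. It is the transform of a $\Z_p$-valued measure on $\widehat\Z$:
$$\psi_\sigma(\alpha)=\int\alpha^t\,d\nu_\sigma(t).$$
We often omit $\sigma$. The following facts are known (\cite{AND}, \cite{IHA3}, \cite{NW}).

\begin{Lemma}\label{jacobi}
1) If $n\nmid t$, then $\nu_\sigma(t+n\widehat\Z)=\pm\kappa_\sigma(1-\zeta_n^t)$, with a universal sign. Moreover $\psi(1)=0$ and $\psi(\alpha^{-1})=\psi(\alpha)$.

\noindent 2) We have:
$$d\log F=-\psi(\alpha)\,d\log\alpha-\psi(\beta)\,d\log\beta-\psi(\gamma)\,d\log\gamma .$$
\end{Lemma}
\begin{Proof}
1) View $f_\sigma$ as a loop on the cover $\mathbb G_m\setminus\mu_n$, with coordinate $X^{1/n}$. Then $\nu_\sigma(t+n\widehat\Z)$ is the coefficient of $x^tyx^{-t}$ in its homology class, that is, its winding number around $\zeta_n^{\pm t}$. This number is read on the $p$-power roots of $1-\zeta_n^{\mp t}X^{1/n}$, whose values at the ends of the path are $1$ and $1-\zeta_n^{\mp t}$. This gives the formula. The measure is even because $\kappa_\sigma$ vanishes on roots of unity. Its total mass is $0$ because $f_\sigma\in[\Pi,\Pi]$.

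2) Let $\chi$ be nondegenerate of finite order. Then $F_\sigma(\chi)$ is the eigenvalue of $\sigma$ on a line in the cohomology of a Fermat quotient. Frobenius elements act on these lines by Jacobi sums (\cite{WEI}). The expression of Jacobi sums by Gauss sums, together with Chebotarev's theorem, gives
$$F(\alpha,\beta)=F(\beta,\alpha),\qquad F(\alpha,\beta)F(\alpha\beta,\lambda)=F(\alpha,\beta\lambda)F(\beta,\lambda)$$
at all points of finite order where the characters involved are nondegenerate. By density these identities hold everywhere. The logarithmic derivative of the second one at $\lambda=1$ gives $\beta\partial_\beta\log F=\psi(\gamma)-\psi(\beta)$. By symmetry, $\alpha\partial_\alpha\log F=\psi(\gamma)-\psi(\alpha)$.
\end{Proof}

\section{Commutators and Triangular Representations}

Let $(\chi_1,\chi_2,\chi_3)$ be any triple. For $r,s,t\in\overline\Q_p$, set
$$U(r,s,t)=\begin{pmatrix}1&r&t\\0&1&s\\0&0&1\end{pmatrix},$$
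and define a continuous representation $\rho_{r,s,t}$ of $\Pi$ by
$$x\mapsto\diag(\alpha_1\alpha_2,\alpha_2,1),\qquad y\mapsto U(r,s,t)\,\diag(\beta_1\beta_2,\beta_2,1).$$
Multiplying matrices, we find that $\rho_{r,s,t}(w)$ is equal to
\begin{equation}\label{rho}
U\bigl(rD_{\chi_1}(w),\,sD_{\chi_2}(w),\,tD_{\chi_1\chi_2}(w)+rsE(w)\bigr)\,\diag(\chi_1\chi_2(w),\chi_2(w),1),
\end{equation}
where $E(w)\in\Z_p[[\widehat\Z^4]]$ is a function of $(\chi_1,\chi_2)$ only. Hence, for $\sigma\in G$, the representation $\rho_{r,s,t}\circ\sigma$ has parameters
$$\bigl(rF_\sigma(\chi_1),\ sF_\sigma(\chi_2),\ tF_\sigma(\chi_1\chi_2)+rsE(\sigma(y))\bigr).$$
For $rs\neq0$, the quantity $u=t/rs$ is therefore changed by an affine map $u\mapsto A_\sigma u+B_\sigma$, with
$$A_\sigma=\frac{F_\sigma(\chi_1\chi_2)}{F_\sigma(\chi_1)F_\sigma(\chi_2)},\qquad B_\sigma=\frac{E(\sigma(y))}{F_\sigma(\chi_1)F_\sigma(\chi_2)}.$$
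Fix $\sigma,\tau\in G$. Their affine maps commute if and only if $(A-1)\wedge B=0$.

\begin{Lemma}\label{div}
There is an analytic function $R=R_{\sigma,\tau}$ on the set of triples such that
$$(A-1)\wedge B=(\alpha_1-1)(\alpha_2-1)(\beta_3-1)(\gamma_3-1)\,R .$$
\end{Lemma}
\begin{Proof}
Put $u_y=1/(1-\beta_1)$ and $u_z=1/(1-\alpha_1\beta_1)$. For $\rho=\rho_{r,s,t}$ with $rs\neq0$, a direct computation gives:
\begin{itemize}
\item[-] if $\beta_3=1$ and $\beta_1\neq1$, then $\rho(y)$ is diagonalizable exactly when $u=u_y$;
\item[-] if $\gamma_3=1$ and $\gamma_1\neq1$, then $\rho(yx)$ is diagonalizable exactly when $u=u_z$;
\item[-] if $\alpha_1=1$ and $\alpha_2,\beta_1\neq1$, then the first coordinate line has a stable complement exactly when $u=u_y$;
\item[-] if $\alpha_2=1$ and $\alpha_1,\beta_2\neq1$, then $\rho$ has a nonzero fixed vector exactly when $u=\beta_2/(\beta_2-1)$.
\end{itemize}
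Each of these four properties is preserved by $G$. So in each case the affine maps have a common fixed point, and $(A-1)\wedge B=0$. On a residue class, each of the four factors is a unit or a prime element of the ring of power series, and no two of these primes are associate. This ring is factorial, so the product divides $(A-1)\wedge B$.
\end{Proof}

For $\alpha\beta\gamma=1$, we set:
$$\delta(\alpha,\beta,\gamma)=(\psi(\beta)-\psi(\alpha))\wedge(\psi(\gamma)-\psi(\alpha)).$$

\begin{Proposition}\label{formulas}
1) If $\beta_1=\beta_2=\beta_3=1$, then
$$(\alpha_1-1)(\alpha_2-1)(\alpha_3^{-1}-1)\,R=\delta(\alpha_1,\alpha_2,\alpha_3).$$
2) If $\chi_3=1$ and $\chi_1=(\alpha,\beta,\gamma)$, then
$$(1-\alpha^{-1})(1-\beta^{-1})(1-\gamma^{-1})\,R=\delta(\alpha,\beta,\gamma).$$
\end{Proposition}
\begin{Proof}
1) Write $\psi_i=\psi(\alpha_i)$, so that $\psi(\alpha_1\alpha_2)=\psi_3$. When $\beta_1=\beta_2=1$, we have $F(\chi_1)=F(\chi_2)=1$, $\rho_{1,1,0}(y)=U(1,1,0)$ and $\rho_{1,1,0}(f_\sigma)=U(\psi_1,\psi_2,*)$. Conjugating, we get $B=\psi_2-\psi_1$. To first order in $\beta_1-1$ and $\beta_2-1$,
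$$A-1=(\beta_1-1)(\psi_3-\psi_1)+(\beta_2-1)(\psi_3-\psi_2).$$
Thus $(A-1)\wedge B=(\beta_3-1)\,\delta(\alpha_1,\alpha_2,\alpha_3)$ to first order, and we compare with Lemma \ref{div}.

2) We may assume that $\chi_1$ is nondegenerate. We keep it fixed and let $\chi_3$ vary near $1$. By the proof of Lemma \ref{div}, $B=(1-A)u_y$ when $\beta_3=1$, and $B=(1-A)u_z$ when $\gamma_3=1$. Since $u_y\neq u_z$, we have $A=1$ and $B=0$ at $\chi_3=1$.

Put $\varphi=\psi(\beta)-\psi(\alpha)$ and $\varphi'=\psi(\gamma)-\psi(\alpha)$. We apply Lemma \ref{jacobi} to $A=F(\chi_3^{-1})/(F(\chi_1)F(\chi_1^{-1}\chi_3^{-1}))$. To first order, this gives
$$1-A=(\beta_3-1)\varphi+(\gamma_3-1)\varphi',$$
and consequently
$$B=u_z(\beta_3-1)\varphi+u_y(\gamma_3-1)\varphi'.$$
The quadratic term of $(A-1)\wedge B$ is therefore $(u_z-u_y)(\beta_3-1)(\gamma_3-1)\,\varphi\wedge\varphi'$. We conclude with the equality
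$$u_z-u_y=\frac{1-\alpha}{(1-\beta^{-1})(1-\gamma^{-1})}.$$
\end{Proof}

\begin{Theorem}\label{criterion}
Let $\underline\chi$ be an admissible triple with $R_{\sigma,\tau}(\underline\chi)\neq0$, and let $g$ be the commutator of $\sigma$ and $\tau$. Then $\langle\Cer(C),g\rangle_{\underline\chi}\neq0$. If moreover $\underline\chi$ has level three, then $\Cer(C)$ has infinite order modulo algebraic equivalence.
\end{Theorem}
\begin{Proof}
The element $g$ acts trivially on $H$, because $G$ acts diagonally in the basis $(D_\chi)$. The affine maps of $\sigma$ and $\tau$ do not commute. So, with $\rho=\rho_{1,1,0}$, we have $\rho\circ g=\rho_{1,1,\lambda}$ for some $\lambda\neq0$.

The restriction of $\rho$ to ${\rm Ker}\,\chi_C$ is unipotent, and its image is a pro-$p$ group. Each of $\rho(x),\rho(y),\rho(z)$ has three distinct eigenvalues. Hence the inertia subgroups of ${\rm Ker}\,\chi_C$ have images which are both semisimple and unipotent, and so are trivial. Thus $\rho$ induces a representation of $\pi$. By (\ref{rho}), for $w,w'\in\pi$:
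$$\rho([w,w'])=U\bigl(0,0,(D_{\chi_1}\wedge D_{\chi_2})(w\wedge w')\bigr),$$
$$\rho(g(w)w^{-1})=U\bigl(0,0,\lambda D_{\chi_3^{-1}}(w)\bigr).$$
So the map of (HM1), followed by $D_{\chi_1}\wedge D_{\chi_2}$, is $\lambda D_{\chi_3^{-1}}$. Evaluate it at the element of $H\otimes\overline\Q_p$ which is Poincar\'e dual to $D_{\chi_3}$. We find that $\langle\Cer(C),g\rangle_{\underline\chi}$ is a nonzero multiple of the cup product of $D_{\chi_3}$ and $D_{\chi_3^{-1}}$, so it is nonzero. The last assertion comes from Lemma \ref{vanish}.
\end{Proof}

\section{Cyclotomic Units modulo $p$-th Powers}

Our aim here is to choose $\sigma$ and $\tau$. Let $V=(\Q^{ab})^*\otimes\overline\F_p$, written additively, and let $[\eta]$ be the class of $\eta$. The $\kappa_\sigma$ induce linear forms on $V$. By Kummer theory, if $v_1,v_2\in V$ are linearly independent, then $\kappa(v_1)\wedge\kappa(v_2)\neq0$ for some $\sigma,\tau$.

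Let $m$ be prime to $p$. If $\eta\in\Q(\zeta_{mp})^*$ has a $p$-th root in $\Q^{ab}$, then $\Gal(\Q(\zeta_{mp})/\Q(\zeta_m))$ acts by $\omega$ on the class of $\eta$ modulo $p$-th powers. On the classes considered below it acts by $1$, $\omega^{-1}$, $\omega^{-2}$ or $\omega^{-4}$, and these characters differ from $\omega$. To prove $[\eta]\neq0$, it is thus enough to show that $\eta$ is not a $p$-th power in $\Q(\zeta_{mp})$.

We will use Gras's Conjecture, proved by Mazur and Wiles (\cite{MW}). For a real abelian field of degree prime to $p$ and a nontrivial character, it says that the corresponding components of the $p$-class group and of (units/cyclotomic units)$\,\otimes\,\Z_p$ have the same order.

\begin{Lemma}\label{soule}
Let ${\cal E}_k=\prod_{t=1}^{p-1}(1-\zeta_p^t)^{t^k}$. Then $[{\cal E}_2]$ and $[{\cal E}_4]$ are linearly independent.
\end{Lemma}
\begin{Proof}
They belong to the distinct characters $\omega^{-2}$ and $\omega^{-4}$, so we must show that they are nonzero. If $p=5$, then $[{\cal E}_4]=[5]\neq0$. In the other cases $\omega^{-k}\neq1$, and ${\cal E}_k$ generates the $\omega^{-k}$-component of the cyclotomic units modulo $p$-th powers. The $\omega^{-k}$-component of the $p$-class group of $\Q(\zeta_p)$ is trivial, by \cite{KUR} for $k=2$ and by \cite{DEKM} for $k=4$. These are the consequences of the vanishing of $K_4(\Z)$ and $K_8(\Z)$. By Gras's Conjecture, ${\cal E}_k$ is not a $p$-th power.
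\end{Proof}

In the rest of this section, $q\geq5$ is a prime distinct from $p$, and $\zeta$ is a primitive $q$-th root of unity.

\begin{Lemma}\label{dilog}
Let $\eta(\zeta)=\prod_{t=1}^{p-1}(1-\zeta\zeta_p^t)^t$. If $q>p$ or $q=5$, then $[\eta(\zeta)]\neq0$.
\end{Lemma}
\begin{Proof}
The class of $\eta(\zeta)$ is, up to sign, the $\omega^{-1}$-component of that of $1-\zeta\zeta_p$. By conjugation, it suffices to treat one $\zeta$.

Let $q>p$. Write a unit of $\Z_p[\zeta][\zeta_p]$ as $f(\zeta_p)$ with $f\in\Z_p[\zeta][T]$, and put $\partial=T\,d/dT$. The value of $\partial^{p-3}(\partial f/f)$ at $T=1$ is well defined modulo $p$. This is Kummer's logarithmic derivative. It is additive, so it vanishes on $p$-th powers. On $\eta(\zeta)$ it takes the value
$$-\sum_{t=1}^{p-1}t^{p-1}\cdot\partial^{p-3}\Bigl(\frac T{1-T}\Bigr)(\zeta)\equiv\frac1{1-\zeta^p}\sum_{n=1}^{p-1}n^{p-3}\zeta^n\pmod p .$$
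The polynomial $\sum_{n=1}^{p-1}n^{p-3}T^n$ has at most $p-2$ nonzero roots in $\overline\F_p$, and there are $q-1>p-2$ choices for $\zeta$.

Let $q=5$. We have $K_2(\Z[\zeta_5])=0$ by \cite{ZX}. By Tate's theorem (\cite{TAT}, \S6), the $\omega^{-1}$-component of ${\rm Pic}(\Z[\zeta_{5p},1/p])/p$ embeds in $K_2(\Z[\zeta_5])/p$, so it is trivial. The primes above $p$ are fixed by $\Gal(\Q(\zeta_{5p})/\Q(\zeta_5))$, so the $\omega^{-1}$-component of the $p$-class group of $\Q(\zeta_{5p})$ is trivial too. Let $\phi$ be an odd character modulo $5$. Then $\phi\omega^{-1}$ is even of conductor $5p$, and the corresponding component of the cyclotomic units is generated by the projection of $1-\zeta\zeta_p$. By Gras's Conjecture this projection is not a $p$-th power. Hence neither is $\eta(\zeta)$.
\end{Proof}

\begin{Lemma}\label{height}
If $q\geq7$, then $[1+\zeta]$ and $[1+\zeta^2]$ are linearly independent, and $[1+\zeta+\zeta^2]\neq0$.
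\end{Lemma}
\begin{Proof}
Up to roots of unity and conjugation, we have to consider the real units $c_1=\zeta+\zeta^{-1}$ and $c_2=c_1^2-2$, and the real unit $1+c_1$. Let ${\rm ht}$ be the absolute logarithmic height. By Schinzel's theorem (\cite{SCH}), a totally real unit other than $\pm1$ has height at least $\frac12\log\frac{1+\sqrt5}2>0.24$. The mean of the squares of the conjugates is less than $2$ for $c_1$, and less than $3$ for $1+c_1$. Since $\log^+|t|\leq t^2/(2e)$, we get:
$$0<{\rm ht}(c_1)={\rm ht}(c_2)<\frac1e,\qquad0<{\rm ht}(1+c_1)<\frac3{2e}.$$
As $3/(2ep)<0.24$, the unit $1+c_1$ is not a $p$-th power in $\Q(c_1)$, hence not in $\Q(\zeta_{pq})$.

Suppose that $[c_1]$ and $[c_2]$ are dependent. The pairs $(i,j)$ such that $c_1^ic_2^j$ is a $p$-th power in $\Q(c_1)$ form a lattice of index at most $p$ in $\Z^2$. By Minkowski's theorem, $c_1^ic_2^j=w^p$ with $0<|i|+|j|\leq\sqrt{2p}$. Then ${\rm ht}(w)<\sqrt{2/p}\,/e<0.24$, so $w=\pm1$. Comparing heights gives $|i|=|j|$, and so $c_1^2-2=\pm c_1^{\pm1}$. All roots of these four equations have degree at most $2$, whereas $c_1$ has degree at least $3$.
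\end{Proof}

We write $\psi'=\alpha\,d\psi/d\alpha$.

\begin{Proposition}\label{choice}
Let $\xi\in\cal O$ be a primitive $q$-th root of unity. Each of the following holds for a suitable pair $\sigma,\tau$.

\noindent 1) On the residue class of $(1,1,1)$, the function $\delta(\alpha_1,\alpha_2,\alpha_3)$ is the product of $\prod_i(\alpha_i-1)\prod_{i<j}(\alpha_i-\alpha_j)$ and an invertible power series.

\noindent 2) If $q\geq7$, one of $\delta(\xi,\xi^2,\xi^{-3})$ and $\delta(\xi,\xi^3,\xi^{-4})$ is a unit.

\noindent 3) If $q=5$, then $\psi(\xi)\wedge\psi'(\xi)$ is a unit.

\noindent 4) If $q>p$, then $(\psi(\xi^2)-\psi(\xi))\wedge\psi'(\xi)$ is a unit.
\end{Proposition}
\begin{Proof}
1) Put $T=\alpha+\alpha^{-1}-2$. Since $\nu$ is even of total mass zero, we have $\psi=m_1T+m_2T^2+\cdots$ in $\Z_p[[T]]$, with
$$m_1=\int\frac{t^2}2\,d\nu,\qquad m_2=\int\frac{t^4-t^2}{24}\,d\nu .$$
By Lemma \ref{jacobi}, $48\,m_1\wedge m_2\equiv\kappa({\cal E}_2)\wedge\kappa({\cal E}_4)\pmod p$. By Lemma \ref{soule} we can make this a unit. Now $\delta$ is an alternating series in the values $T_1,T_2,T_3$ of $T$, namely
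$$\delta=(m_1\wedge m_2+\cdots)\prod_{i<j}(T_j-T_i),$$
and $T_j-T_i=(\alpha_j-\alpha_i)(1-\alpha_k)$ for $\{i,j,k\}=\{1,2,3\}$.

2) We identify $\xi$ with its image in $\overline\F_p$. The reduction of $\psi_\sigma(\xi)$ is $\pm\kappa_\sigma(P(\xi))$, where
$$P(\xi)=\sum_{j=1}^{q-1}(\xi^j-1)[1-\zeta_q^j]\in V.$$
Suppose that $\sum_{t\in\F_q^*}\lambda_tP(\xi^t)=0$. Applying $\Gal(\Q(\zeta_q)/\Q)$, we see that this relation holds for every $q$-th root of unity $\xi$. By Fourier inversion, $\sum_t\lambda_t[1-\zeta_q^{j/t}]=0$ for all $j\in\F_q^*$. Hence Lemma \ref{height} shows that $P(\xi)\neq P(\xi^3)$ and that the points $P(\xi),P(\xi^2),P(\xi^4)$ are not collinear. So one of $P(\xi^2),P(\xi^4)$ lies off the line through $P(\xi)$ and $P(\xi^3)$. Since $\psi$ is even, this gives 2).

3) and 4) We have $\psi'(\xi)=\int t\xi^t\,d\nu$. Lemma \ref{jacobi} with $n=pq$ shows that its reduction is a fixed nonzero multiple of $\kappa_\sigma(P'(\xi))$, where, for a suitable $\zeta$,
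$$P'(\xi)=\sum_{j=0}^{q-1}\xi^j[\eta(\zeta^j)].$$
Here $[\eta(1)]=0$, as one sees by pairing $t$ with $-t$. Also $P'(1)=0$, since it is a multiple of $[\eta(1)]$. As before, $P'(\xi)=0$ would then give $[\eta(\zeta)]=0$, contrary to Lemma \ref{dilog}. The argument of 2) gives $P(\xi)\neq0$, because $1-\zeta_q$ generates a prime ideal, and $P(\xi^2)\neq P(\xi)$ for $q\geq7$. Finally, $\Gal(\Q(\zeta_{pq})/\Q(\zeta_q))$ fixes $P(\xi)$ and $P(\xi^2)$ and acts on $P'(\xi)$ by $\omega^{-1}$. So in both cases the two vectors involved are independent.
\end{Proof}

\section{Fermat Quotients of Prime Power Degree}

In this section $\sigma$ and $\tau$ are as in Proposition \ref{choice} 1), and $\chi=(\alpha,\beta,\gamma)$ varies in the residue class of the trivial character.

\begin{Proposition}\label{factor}
Let $h_1,h_2,h_3$ be nonzero integers with sum zero. There is $S\in\Z_p[[\alpha-1,\beta-1]]$ such that
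$$R(\chi^{h_1},\chi^{h_2},\chi^{h_3})=(\alpha-\beta)(\beta-\gamma)(\gamma-\alpha)\,S(\alpha,\beta).$$
Up to an invertible series,
$$S(\alpha,1)=\prod_{i<j}\frac{\alpha^{h_i}-\alpha^{h_j}}{\alpha-1}.$$
In particular, $S$ is invertible if the $h_i$ are distinct modulo $p$.
\end{Proposition}
\begin{Proof}
Let $\chi$ have large $p$-power order, with two of $\alpha,\beta,\gamma$ equal. The corresponding curve is hyperelliptic and the triple $(\chi^{h_i})$ is admissible for it. By Lemma \ref{vanish} 2) and Theorem \ref{criterion}, $R$ vanishes at this triple. A nonzero power series in one variable over $\Z_p$ has finitely many zeros in the open unit disc. So the left-hand side is divisible by each of $\alpha-\beta$, $\beta-\gamma$, $\gamma-\alpha$. These are pairwise non-associate primes, which gives $S$.

For $\beta=1$, their product is $(\alpha-1)^3$ up to a unit. By Propositions \ref{formulas} 1) and \ref{choice} 1), the left-hand side is then $\prod_{i<j}(\alpha^{h_i}-\alpha^{h_j})$ up to a unit.
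\end{Proof}

We still have to produce triples of level three.

\begin{Lemma}\label{count}
Let $\varepsilon_1,\varepsilon_2,\varepsilon_3:\F_p^*\to\{\pm1\}$ be functions of mean zero. The number of $(r_1,r_2,r_3)\in(\F_p^*)^3$ with sum zero and $\varepsilon_1(r_1)=\varepsilon_2(r_2)=\varepsilon_3(r_3)$ is
$$\frac14\Bigl((p-1)(p-2)-\sum_{i<j}\sum_{r\neq0}\varepsilon_i(r)\varepsilon_j(-r)\Bigr).$$
It is positive if $p\geq7$, or if $p=5$ and $\varepsilon_1$ is not even.
\end{Lemma}
\begin{Proof}
Sum $\frac14(1+\sum_{i<j}\varepsilon_i(r_i)\varepsilon_j(r_j))$ over the $(p-1)(p-2)$ solutions of $r_1+r_2+r_3=0$. Each pair $(r_i,r_j)$ with $r_i+r_j\neq0$ occurs once, and this gives the formula. The double sum is at most $3(p-1)$. Equality forces $\varepsilon_1(r)=\varepsilon_2(-r)=\varepsilon_3(r)=\varepsilon_1(-r)$ for all $r$.
\end{Proof}

\begin{Theorem}\label{prime}
Let $N=p$, and let $a,b,c$ be distinct. Then $\Cer(C)$ has infinite order modulo algebraic equivalence. Its images under $\Z[\zeta_p]\subset{\rm End}(\Jac(C))$ generate a subgroup of rank at least $(p-1)(p-11)/24$ in the Griffiths group.
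\end{Theorem}
\begin{Proof}
Let $\Sigma$ be the set of subsets $\{h_1,h_2,h_3\}\subset\F_p^*$ with three elements and sum zero, such that $\underline\chi=(\chi_C^{h_i})$ has level three. By Proposition \ref{factor} and Theorem \ref{criterion}, $\langle\Cer(C),g\rangle_{\underline\chi}\neq0$ for all of them, with the same $g$.

Apply Lemma \ref{count} with all three functions equal to the odd function $r\mapsto\varepsilon(\chi_C^r)$. It gives $(p^2-1)/4$ solutions, and at most $3(p-1)$ of them have a repeated entry. Thus $|\Sigma|\geq(p-1)(p-11)/24$, and $\Sigma$ is not empty for $p\geq13$. For $p=7$ we may assume $(a,b,c)=(1,2,4)$, and then $\{1,2,4\}\in\Sigma$. For $p=11$ we may assume $(a,b,c)=(1,2,8)$, and then $\{1,3,7\}\in\Sigma$. This proves the first assertion.

An element $\phi\in\Z[\zeta_p]$ acts on the $D_{\chi_C^h}$ through the $p-1$ embeddings of $\Q(\zeta_p)$. So $\langle\phi_*\Cer(C),g\rangle_{\underline\chi}$ is a nonzero multiple of a cubic monomial in the conjugates of $\phi$. Distinct elements of $\Sigma$ give distinct monomials, hence linearly independent functions of $\phi$. By Lemma \ref{vanish} 1), the rank is at least $|\Sigma|$.
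\end{Proof}

\begin{Proposition}\label{power}
Let $N=p^k$ with $k\geq2$, and let $a,b,c$ be distinct. If $p^{k-1}$ divides $b$ or $b-a$, then $\Cer(C)$ has infinite order modulo algebraic equivalence.
\end{Proposition}
\begin{Proof}
We may assume $a=1$. We will find integers $0<h_i<N$ with sum $N$ and $\varepsilon(\chi_C^{h_i})=1$, and apply Proposition \ref{factor} to $(h_1-N,h_2,h_3)$. By Theorem \ref{criterion}, we only need $S(\alpha,\beta)\neq0$ at $\chi_C$.

Suppose that $b=1+sp^{k-1}$. Let $h_1=(N-p)/2$, let $0<h_2<p$ satisfy $sh_2\equiv1\pmod p$, and let $h_3=N-h_1-h_2$. Then $|h_3-N/2|<p/2$. The fractional parts of the $bh_i/N$ are
$$\frac{h_1}N,\qquad\frac{h_2}N+\frac1p,\qquad\frac{h_3}N-\frac1p,$$
and each is less than the corresponding $1-h_i/N$. So the three signs are $1$. The $h_i$ are congruent to $0,h_2,-h_2$ modulo $p$, so $S$ is invertible.

Suppose that $b=sp^{k-1}$. Let $(r_1,r_2,r_3)$ be $(p-3,2,1)$ if $p\geq7$, and $(3,1,1)$ if $p=5$. Choose $h_i$ with sum $N$ such that
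$$sh_i\equiv r_i\pmod p,\qquad0<h_1<p,\qquad0<h_3-h_2\leq2p.$$
Then $0<h_2<N/2$ and $h_3<N/2+p$. Hence $h_i/N+r_i/p<1$ for each $i$, and the three signs are $1$. If $p\geq7$, the series $S$ is invertible. If $p=5$, then $h_3-h_2$ is $5$ or $10$, and the other two differences are prime to $5$. Therefore
$$v(S(\alpha,1))=v(\alpha^5-1)-v(\alpha-1)=5^{1-k}<\frac14=v(\beta-1).$$
Since $S(\alpha,\beta)\equiv S(\alpha,1)$ modulo $\beta-1$, it is nonzero.
\end{Proof}

\section{Fermat Quotients of Degree Prime to $6$}

We call {\sl special forms} the six linear forms
$$a,\quad b,\quad c,\quad a-b,\quad b-c,\quad c-a.$$
As forms in $(a,b)$, any two of them have determinant $\pm1$, $\pm2$ or $\pm3$. So at most one of them vanishes modulo a given prime factor of $N$.

\begin{Proposition}\label{two}
Let $N$ be a product of two distinct primes. Assume that one special form vanishes modulo the first, and a different one vanishes modulo the second. Then $\Cer(C)$ has infinite order modulo algebraic equivalence.
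\end{Proposition}
\begin{Proof}
We write $N=pq$, and in each case we specify which factor is the prime $p$ of the previous sections. By Theorem \ref{criterion}, we need a triple of level three at which some $R_{\sigma,\tau}$ is nonzero.

Assume first that $abc$ is not prime to $N$. Let $q$ be the largest prime factor of $N$ which divides $abc$. We may assume $q\mid b$. The powers of $\chi_C$ are then
$$\chi_{m,r}=\Bigl({\bf e}\Bigl(\frac mq+\frac{dr}p\Bigr),\ {\bf e}\Bigl(\frac rp\Bigr),\ {\bf e}\Bigl(-\frac mq-\frac{(d+1)r}p\Bigr)\Bigr),\qquad m\in\F_q,\ r\in\F_p,$$
for some fixed $d$. Exchanging $a$ and $c$ if necessary, we take $0\leq d\leq p-2$. If $d\neq0$, the function $r\mapsto\varepsilon(\chi_{m,r})$ on $\F_p^*$ has mean zero for every $m$. Indeed, as $r$ varies, the first and third coordinates run through mutually inverse sets. Their fractional parts thus add up to $p-1$, and those of the second coordinate add up to $(p-1)/2$.

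\medskip\noindent{\sl Case 1: $q\geq7$.} By Proposition \ref{choice} 2), there is $(n_1,n_2,n_3)$, equal to $(1,2,-3)$ or $(1,3,-4)$, such that $\delta(\zeta_q^{n_1},\zeta_q^{n_2},\zeta_q^{n_3})$ is a unit. By Proposition \ref{formulas} 1), $R$ is a unit at the triple $(\chi_{n_i,0})$, hence on its whole residue class. In particular, $R$ is nonzero at every triple $(\chi_{n_i,r_i})$. Level three is invariant under conjugation. It is therefore enough to find $m\neq0$, and nonzero $r_i$ with sum zero, such that the three signs $\varepsilon(\chi_{mn_i,r_i})$ are equal.

If $d\neq0$, we take $m=1$ and use Lemma \ref{count}. It applies also for $p=5$: since $1/q<1/5$ and $1\leq d\leq3$, we have $\varepsilon(\chi_{1,1})=1$ and $\varepsilon(\chi_{1,4})=-1$.

If $d=0$, we take $m=\lfloor q/4\rfloor$. The fractional parts $t_i$ of the $mn_i/q$ are less than $4/5$ and have sum $1$. Let $r_i^*$ be the largest integer less than $p(1-t_i)$. Then $r_i^*\geq1$ and $\sum r_i^*\geq2p-3\geq p$. So there are integers $1\leq r_i\leq r_i^*$ with sum $p$. For these, $t_i+r_i/p<1$, and the three signs are $1$.

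\medskip\noindent{\sl Case 2: $q=5$.} Then $p\geq7$ and $d\neq0$. Lemma \ref{count} gives a triple $(\chi_{1,r_1},\chi_{-1,r_2},\chi_{0,r_3})$ of level three. At the centre of its residue class we have $\chi_1=(\xi,1,\xi^{-1})$, with $\xi=\zeta_5$, and $\chi_3=1$. In Proposition \ref{formulas} 2), put $\alpha=\xi$ and let $\beta$ tend to $1$. The value of $R$ at the centre is then given by
$$(1-\xi^{-1})(1-\xi)\,R=-\psi(\xi)\wedge\psi'(\xi).$$
By Proposition \ref{choice} 3), we can make $R$ a unit on this residue class.

\medskip\noindent{\sl Case 3: $abc$ is prime to $N$.} We now name the primes so that $p<q$. After a permutation, $a\equiv b\pmod q$ and $a\equiv c\pmod p$. So $\chi_C=\chi_q\chi_p$, where
$$\chi_q=(\xi,\xi,\xi^{-2}),\qquad\chi_p=(\zeta,\zeta^{-2},\zeta),$$
with $\xi$ of order $q$ and $\zeta$ of order $p$. For integers $r,s$, consider the triple
$$\underline\chi_{r,s}=(\chi_q\chi_p^r,\ \chi_q^{-1}\chi_p^s,\ \chi_p^{-r-s}).$$
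These triples lie in one residue class, with centre $\underline\chi_{0,0}$. By Proposition \ref{formulas} 2), $R$ vanishes at the centre. Hence
$$R(\underline\chi_{r,s})\equiv(\lambda r+\lambda's)(\zeta-1)\pmod{(\zeta-1)^2}$$
for some $\lambda,\lambda'\in\cal O$. For $(r,s)=(1,-1)$, the same formula shows that $R$ is a unit times
$$\delta(\xi\zeta,\xi\zeta^{-2},\xi^{-2}\zeta)\equiv-3(\zeta-1)\,\psi'(\xi)\wedge(\psi(\xi^2)-\psi(\xi))\pmod{(\zeta-1)^2}.$$
By Proposition \ref{choice} 4), we can make $\lambda-\lambda'$ a unit. Then $R$ is nonzero at $\underline\chi_{1,0}$ or at $\underline\chi_{0,1}$.

Up to order, both are conjugates of $(\chi_q,\chi_p,\chi_q^{-1}\chi_p^{-1})$. This triple has level three. To see it, conjugate so that $\xi={\bf e}(t)$ and $\zeta={\bf e}(t')$, with $t=(q-1)/2q$ and $t'=(p-1)/2p$. Both numbers lie in $[2/5,1/2)$, so $\varepsilon(\chi_q)=\varepsilon(\chi_p)=1$. The fractional parts for $\chi_q\chi_p$ are $t+t'$, $1+t-2t'$ and $1+t'-2t$. Their sum is $2$, so $\varepsilon(\chi_q^{-1}\chi_p^{-1})=1$.
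\end{Proof}

\begin{Theorem}\label{main}
Let $N$ be prime to $6$, and let $C$ be the curve $Y^N=X^a(1-X)^b$, where $a$, $b$ and $c=-a-b$ are nonzero modulo $N$ and generate $\Z/N\Z$. Then these three conditions are equivalent:

\noindent 1) $\Cer(C)$ has finite order modulo algebraic equivalence;

\noindent 2) two of $a,b,c$ are equal modulo $N$;

\noindent 3) $C$ is hyperelliptic.
\end{Theorem}
\begin{Proof}
We know that 2) implies 3) and that 3) implies 1). Assume that 2) fails, so that no special form vanishes modulo $N$. Let $N'$ be a minimal divisor of $N$ with this property, and let $C'$ be the corresponding quotient of $C$. Modulo algebraic equivalence, the push-forward of $\Cer(C)$ is $(N/N')\,\Cer(C')$. So we may assume $N=N'$.

If $N$ is prime, Theorem \ref{prime} shows that 1) fails. Otherwise, by minimality, exactly one special form vanishes modulo each prime factor of $N$. If two primes give different forms, then $N$ is their product, again by minimality, and Proposition \ref{two} applies. If all primes give the same form, this form is nonzero modulo some prime power dividing $N$. By minimality $N=p^k$ and the form is divisible by $p^{k-1}$. After a permutation of $a,b,c$, Proposition \ref{power} applies.
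\end{Proof}

For instance, the Ceresa cycle of $Y^m=X^n+1$ has infinite order modulo algebraic equivalence whenever $m,n>1$ are coprime and prime to $6$. This is the case $(N,a,b)=(mn,m,n)$.

Let $W_k$ be the image of $C^k$ in $\Jac(C)$. As in \cite{OTS}, the study of the higher Ceresa cycles reduces to that of the first one.

\begin{Corollary}
Let $N$ be prime to $6$, and assume that $C$ is not hyperelliptic. Then $W_k-W_k^-$ has infinite order modulo algebraic equivalence for $1\leq k\leq{\rm genus}(C)-2$.
\end{Corollary}
\begin{Proof}
The cycle $k!\,W_k$ is the $k$-th Pontryagin power of $C$. So the Abel-Jacobi class of $k!(W_k-W_k^-)$ is $k\,\cl(\Cer(C))\wedge\theta^{k-1}$. In the given range, multiplication by $\theta^{k-1}$ is injective on $\Lambda^3H_1(C,\Q)$. It has a left inverse which is equivariant for the symplectic group, hence compatible, after a Tate twist, with the Hodge structures and the Galois actions. If $W_k-W_k^-$ had finite order, then over some number field $\cl(\Cer(C))$ would come from a Hodge substructure of level at most one. The same would hold for the curve $C'$ of the previous proof. The argument of Lemma \ref{vanish} 1) would then contradict the nonvanishing established for $C'$.
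\end{Proof}

For arbitrary $N$, Theorem \ref{main} shows that $\Cer(C)$ has infinite order modulo algebraic equivalence as soon as no special form vanishes modulo the largest divisor of $N$ which is prime to $6$. The remaining curves include the examples of \cite{BS} and \cite{LS}, and we leave them as a question:
\begin{center}
are there only finitely many non-hyperelliptic cyclic Fermat quotients\\ whose Ceresa cycle has finite order modulo algebraic equivalence?
\end{center}

\end{document}
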